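\documentclass[a4paper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumitem}
\usepackage[hmargin=2.5cm]{geometry}
\usepackage[colorlinks=true]{hyperref}
\setenumerate[1]{label=(\roman*)}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\Ran}{Ran}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\B}{\mathcal B}
\newcommand{\K}{\mathcal K}
\newcommand{\Lev}{\mathscr L}
\newcommand{\X}{\mathscr X}
\newcommand{\eps}{\varepsilon}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\theoremstyle{remark}
\newtheorem*{eg}{Example}

\title{Long-time dynamics of the quadratic Szeg\H{o} equation\\ in the energy space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\renewcommand{\refname}{Bibliography}
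\maketitle

\begin{abstract}
We integrate the quadratic Szeg\H{o} equation
\[ i\partial_tu=2J\Pi(|u|^2)+\bar Ju^2,\qquad J=\int_\T|u|^2u,\]
for all data in the energy space $H^{1/2}_+$. Each non-stationary level set of the conservation laws is a product of circles and lines, in general infinitely many, and the flow is linear in explicit coordinates. As $t\to\pm\infty$, every solution is the sum of an almost periodic solution and of a remainder which escapes to high frequencies. We compute the escaping momentum and the scattering map, and we show that the generic solution is almost periodic. The theory extends to the Besov spaces $B^{1/p}_{p,p}$ for $2\le p\le3$, and the exponent $3$ is sharp: for $p>3$, the generic solution has a relatively compact orbit but is not almost periodic.
\end{abstract}

\section{Introduction}

\paragraph{The equation and its Lax pair.}
Let $L^2_+$ be the Hardy space of the circle, with the normalized inner product $(f|g)=\int_\T f\bar g$ and norm $\|\cdot\|$, and let $\Pi$ be the orthogonal projector onto it. Thirouin \cite{Th1} introduced the equation
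\begin{equation}\label{quad}
i\partial_tu=2J\Pi(|u|^2)+\bar Ju^2,\qquad J=J(u)=\int_\T|u|^2u,
\end{equation}
as a companion to the cubic Szeg\H{o} equation of G\'erard and Grellier \cite{GG10}. Both are models for the transfer of energy between frequencies in the absence of dispersion. The flow of \eqref{quad} conserves $|J|$, the mass $Q=\|u\|^2$ and the momentum $M=(-i\partial_xu|u)$, so its energy space is $H^{1/2}_+$. Data with $J=0$ are stationary.

Consider the antilinear Hankel operators $H_uh=\Pi(u\bar h)$ and $K_uh=\Pi(\bar zu\bar h)$, where $z=e^{ix}$. They are related by
\begin{equation}\label{HK}
H_u^2=K_u^2+(\cdot|u)u .
\end{equation}
Smooth solutions of \eqref{quad} satisfy the Lax equation $\frac d{dt}K_u=[B_u,K_u]$, where $B_uh=-i\Pi((\bar Ju+J\bar u)h)$. For the cubic equation, both $H_u$ and $K_u$ satisfy Lax equations, and this leads to the almost periodicity of all solutions in $H^{1/2}_+$ \cite{GG17}. For \eqref{quad} the spectrum of $H_u^2$ moves, and some rational solutions leave every compact subset of $H^{1/2}_+$ \cite{Th1,Th3}.

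We work in the spaces
\[ \B_p=\{u\in L^2_+\mid K_u\in S_p\},\qquad \|u\|_{\B_p}=\|u\|+\|K_u\|_{S_p},\qquad 2\le p<\infty,\]
where $S_p$ is the Schatten class. By Peller's theorem \cite{Pe}, $\B_p=B^{1/p}_{p,p}\cap L^2_+$. In particular $\B_2=H^{1/2}_+$, and $\|K_u\|_{S_2}^2=M(u)$.

\paragraph{Conservation laws and level sets.}
Let $u\in\B_p$, and let $\sigma_1^2>\sigma_2^2>\cdots$ be the positive eigenvalues of $K_u^2$. They are indexed by a finite or infinite set $\K$, and have multiplicities $m_k$. Put $\sigma_\infty=0$. For $k\in\K\cup\{\infty\}$, let $u_k$ and $w_k$ be the projections of $u$ and of $w:=H_uu=\Pi(|u|^2)$ onto $\ker(K_u^2-\sigma_k^2)$, and set
\[ \lambda_k=2Q+\sigma_k^2,\qquad \ell_k=\lambda_k\|u_k\|^2-\|w_k\|^2 .\]
Thirouin \cite{Th3} proved that the $\sigma_k^2$ and the $\ell_k$ are commuting conservation laws, with $\sum\ell_k=Q^2$. He showed that a rational solution can be unbounded in some $H^s$ only if one of the $\ell_k$ vanishes, and he found the unbounded solutions for which $H_u$ and $K_u$ have rank two. He then asked what the level sets are, which of them are compact, and how to construct angle coordinates on them. The goal he set was the generic behaviour of solutions in $H^{1/2}_+$. We answer these questions on the whole energy space.

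Multiple eigenvalues carry further conserved quantities. For $k\in\K$, set $(\eps_k,u_k^\sharp)=(1,u_k)$ if $\ell_k\ge0$, and $(\eps_k,u_k^\sharp)=(-1,w_k)$ otherwise. We shall see that $u_k^\sharp\neq0$ and that
\begin{equation}\label{Psi}
K_uu_k^\sharp=\sigma_k\Psi_ku_k^\sharp,\qquad \Psi_k(z)=e^{i\psi_k}\prod_{i=1}^{m_k-1}\frac{z-a_{k,i}}{1-\overline{a_{k,i}}z},\quad |a_{k,i}|<1 .
\end{equation}
The \emph{level set} $\Lev(u_0)\subset\B_p$ consists of the functions with the same $\sigma_k$, the same $\ell_k$ and the same zeros of the $\Psi_k$ as $u_0$. It is invariant under the flow. We write
\[ \K_0=\{k\in\K\mid \ell_k=0\}.\]

\paragraph{Linearization of the flow.}
Assume $J\ne0$. For $\zeta\in\C$, put
\[ \lambda=\zeta+2Q,\qquad \ell(\zeta)=\sum_{k\in\K\cup\{\infty\}}\frac{\ell_k}{\sigma_k^2-\zeta},\qquad \Delta=\frac\ell2+\zeta+Q,\qquad R=\Delta^2-\zeta\lambda .\]
The set $G=\{x>0\mid R(x)<0\}$ is a union of \emph{gaps} $G_j=(e_j,d_j)$, $j\in\mathcal J$, which can accumulate only at $0$. One of them, $G_0=(e_0,\infty)$, is unbounded. Let $E=\R\setminus G$ and $\Omega=\C\setminus E$. We denote by $g$ the Green function of $\Omega$, and by $\omega(x,A)$ the harmonic measure of $A\cap E$ seen from $x$. Let $\Theta$ be the holomorphic function on the upper half-plane $\C_+$ such that $\Theta(-2Q)=0$ and such that $\im\Theta$ extends to a harmonic function on $\Omega$, vanishing on $E$ and equal to $\re\sqrt\zeta+O(1)$. All these objects are constant on the level set.

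The coordinates are built from the single function $b(\zeta)=((K_u^2-\zeta)^{-1}w|u)$. Set
\[ d\nu=\mathbf 1_G\,\im\frac{b'(x)}{b(x)}\,dx,\qquad h_y(x)=\omega(x,[-2Q,y])-\mathbf 1_{x<y}\quad(y>0),\]
and define, for $j\in\mathcal J$, $k\in\K$ and $l\in\K_0$,
\begin{equation}\label{coord}
\theta_j=\arg(-b(e_j))+\int h_{e_j}\,d\nu,\qquad
\varphi_k=\eps_k\psi_k+\int h_{\sigma_k^2}\,d\nu,\qquad
\tau_l=\frac1\pi\int g(\sigma_l^2,\cdot)\,d\nu .
\end{equation}

\begin{thm}\label{T1}
Let $2\le p\le3$ and $u_0\in\B_p$ with $J(u_0)\ne0$. Then the integrals \eqref{coord} converge absolutely, and
\[(\theta,\varphi,\tau):\Lev(u_0)\longrightarrow\T^{\mathcal J}\times\T^{\K}\times\R^{\K_0}\]
is a homeomorphism, the target having the product topology. Along solutions of \eqref{quad},
\[ \dot\theta_j=2|J|\,\Theta(e_j),\qquad \dot\varphi_k=2|J|\re\Theta(\sigma_k^2),\qquad \dot\tau_l=2|J|\im\Theta(\sigma_l^2)>0 .\]
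\end{thm}

\paragraph{Long-time behaviour.}
A continuous function from $\R$ to a Banach space is \emph{almost periodic} if its translates form a relatively compact set for uniform convergence. Let $\Lev^\flat$ be the level set obtained from $\Lev(u_0)$ by deleting the eigenvalues indexed by $\K_0$. We shall see that it is not empty, so it is a torus by Theorem \ref{T1}.

\begin{thm}\label{T2}
Under the same assumptions, let $u$ be the solution with $u(0)=u_0$. There are unique solutions $v_+$ and $v_-$, almost periodic with values in $\B_p$, such that
\[ \|u(t)-v_\pm(t)\|\longrightarrow0\quad\text{as }t\to\pm\infty .\]
Moreover:
\begin{enumerate}
\item $v_\pm$ lie on $\Lev^\flat$, and at every time
\begin{equation}\label{shift}
\theta_j(v_\pm)=\theta_j(u)\mp\pi\sum_{l\in\K_0}h_{e_j}(\sigma_l^2),\qquad
\varphi_k(v_\pm)=\varphi_k(u)\mp\pi\sum_{l\in\K_0}h_{\sigma_k^2}(\sigma_l^2).
\end{equation}
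\item As $t\to\pm\infty$, the singular values of $K_{u(t)-v_\pm(t)}$ converge in $\ell^p$ to the $\sigma_l$, $l\in\K_0$, repeated $m_l$ times. If $p=2$, then
\[ M(u(t)-v_\pm(t))\longrightarrow\sum_{l\in\K_0}m_l\sigma_l^2 .\]
\item If $n=\sum_{l\in\K_0}m_l$ is finite, there are $c_i(t)\in\C$ and $p_i(t)$ in the unit disc, with $|p_i(t)|\to1$, such that
\[ u(t)=v_\pm(t)+\sum_{i=1}^n\frac{c_i(t)}{1-p_i(t)z}+o(1)\quad\text{in }\B_p,\text{ as }t\to\pm\infty .\]
\end{enumerate}
In particular, three properties are equivalent: $u$ is almost periodic in $\B_p$; its orbit is relatively compact in $\B_p$; $\ell_k\neq0$ for all $k\in\K$.
\end{thm}

Our last result describes generic data, and shows that the restriction on $p$ is necessary.

\begin{thm}\label{T3}
Let $2\le p<\infty$. For $u_0$ in a dense $G_\delta$ subset of $\B_p$, the level set $\Lev(u_0)$ is compact and the following holds.
\begin{enumerate}
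\item If $p\le3$, the solution is almost periodic with values in $\B_p$.
\item If $p>3$, the solution is not almost periodic, even with values in $L^2$. Hence the flow on $\Lev(u_0)$ is not topologically conjugate to a linear flow on a torus.
\end{enumerate}
\end{thm}

\begin{eg}
For the turbulent homographies of \cite{Th1} we have $\K=\K_0=\{1\}$, $\ell=-Q^2/\zeta$ and $G=(Q/4,\infty)$. Theorem \ref{T2} says that they connect two solutions $v_\pm=c_\pm e^{-3iQ^2t}$ which are constant in space, with
\[ \frac{c_+}{c_-}=\exp\Big(4i\arctan\frac{3\sqrt Q}{\sqrt{4M-Q}}\Big).\]
For $u_0=c/(1-qz)$, Theorem \ref{T1} gives $\dot\theta_0=Q^2(3-|q|^2)/(1-|q|^2)$. This is the pulsation of this traveling wave found in \cite{Th2}.
\end{eg}

We add some comments on earlier work and on the proof.
\begin{itemize}
\item Other equations with a Lax pair for $K_u$ alone are studied in \cite{Xu,BE,GG20}. Our use of weak limits and of Blaschke products follows Xu \cite{Xu} and Thirouin \cite{Th3}. Recently, almost periodicity for half-wave maps \cite{GL} and a resolution theorem for the cubic Szeg\H{o} equation on the line \cite{GG26} were deduced from explicit formulae for the solution. We know of no such formula for \eqref{quad}.
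\item We reduce \eqref{quad} instead to a $2\times2$ Lax matrix of Gaudin type. Its spectral curve $\mu^2=R(\zeta)$ has in general infinite genus. The angles $\theta_j$ are a version of the Abel map of Sodin and Yuditskii \cite{SY}, which was applied to KdV in \cite{BDGL}. That theory rests on two hypotheses on $\Omega$, the Widom condition and the Direct Cauchy Theorem, and almost periodicity can fail without the second \cite{VY}. Here nothing can be assumed about $E$. The key point is that the Hankel structure forces the gaps to be thin:
\[ \int_Gx^{-3/2}\,dx<\infty .\]
This estimate replaces both hypotheses, and it is the origin of the exponent $3$. We exploit it by an argument in the spirit of Benedicks \cite{Be}; see \cite{Yu} for related conditions implying the Direct Cauchy Theorem.
\item We also borrow three tools from the finite-gap theory: Riemann--Hilbert problems with piecewise constant phases \cite{DIZ}, B\"acklund transformations acting as translations \cite{HKR,KV}, and double commutation. Formula \eqref{shift} is analogous to the phase shift caused by solitons on a quasi-periodic background \cite{EMT}.
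\end{itemize}

\paragraph{Open questions.}
We do not compute the symplectic form in the coordinates \eqref{coord}, nor do we decide which tori of infinite dimension are bounded in $H^s$, $s>\frac12$. For $p>3$, the invariant measures on a compact level set remain to be understood. It would also be interesting to adapt the method to the equations of \cite{Xu,BE}.

\paragraph{Plan of the paper.}
Section \ref{S2} contains preliminaries. Section \ref{S3} describes the level sets and the spectral curve for every $p$. Section \ref{S4} provides the potential theory. Theorems \ref{T1}, \ref{T2} and \ref{T3} are proved in Sections \ref{S5}, \ref{S6} and \ref{S7}.

\section{Preliminaries: spectral data and their evolution}\label{S2}

\subsection{Singular values and Blaschke products}

We use the inverse spectral theorem of G\'erard and Grellier for compact Hankel operators, that is, for symbols in $VMO_+$.

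\begin{prop}[\cite{GG14,GG17}]\label{GG}
Let $u\in VMO_+\setminus\{0\}$. Let $\rho>0$ be such that $\mathcal E=\ker(H_u^2-\rho^2)$ or $\mathcal F=\ker(K_u^2-\rho^2)$ is non-zero, and let $u^H$, $u^K$ be the projections of $u$ onto these spaces. Exactly one of the following holds.
\begin{itemize}
\item $\rho$ is \emph{$H$-dominant}: $u^H\ne0$, $\mathcal F=\mathcal E\cap u^\perp$, and $\rho u^H=\Psi^HH_uu^H$ for a Blaschke product $\Psi^H$ of degree $\dim\mathcal F$.
\item $\rho$ is \emph{$K$-dominant}: $u^K\ne0$, $\mathcal E=\mathcal F\cap u^\perp$, and $K_uu^K=\rho\Psi^Ku^K$ for a Blaschke product $\Psi^K$ of degree $\dim\mathcal F-1$.
\end{itemize}
In decreasing order the two types alternate, starting with an $H$-dominant value. Every strictly decreasing sequence of positive numbers, finite or tending to $0$, with one finite Blaschke product attached to each term, arises in this way from exactly one $u$.
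\end{prop}

From now on we write $b_k=(w_k|u_k)$.

\begin{lemma}\label{Bla}
If $\rho$ is $H$-dominant, then $(w|u^H)=\rho\gamma\|u^H\|^2$ with $\gamma=\overline{\Psi^H(0)}$. For $k\in\K$, the vectors $u_k$ and $w_k$ are colinear, $u_k^\sharp\ne0$, and \eqref{Psi} holds with
\begin{equation}\label{cases}
\Psi_k=\begin{cases}
\Psi^K&\text{if }\ell_k\ge0,\\
(\bar b_k/b_k)\,\Psi^K&\text{if }\ell_k<0,\ u_k\ne0,\\
z^{-1}(\Psi^H-\bar\gamma)/(1-\gamma\Psi^H)&\text{if }u_k=0 .
\end{cases}
\end{equation}
\end{lemma}

\begin{proof}
Let $\rho$ be $H$-dominant, and put $f=\rho^{-1}H_uu^H$. Then $u^H=\Psi^Hf$, and $\rho f$ is the projection of $w$ onto $\mathcal E$. Set $\gamma=(f|u^H)/\|u^H\|^2$ and $h=f-\gamma u^H$, so that
\[ h=(1-\gamma\Psi^H)f,\qquad H_uh=\rho(\Psi^H-\bar\gamma)f .\]
We have $(H_uh|1)=(u|h)=0$, whereas $(f|1)=\|u^H\|^2/\rho\ne0$. Hence $\Psi^H(0)=\bar\gamma$ and $K_uh=\bar zH_uh$. If $\rho=\sigma_k$, then $\Psi^H$ has degree $m_k\ge1$, so $|\gamma|<1$, $u_k=0$ and $w_k=\rho h\ne0$. This gives the third case.

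If $\sigma_k$ is $K$-dominant, then $(w|h)=(H_uh|u)=0$ for all $h\in\mathcal E$. Thus $w_k=b_k\|u_k\|^{-2}u_k$, and the first two cases follow from the antilinearity of $K_u$.
\end{proof}

\subsection{Generating functions}

We use the notation $F^*(\zeta)=\overline{F(\bar\zeta)}$. Besides $b$, consider
\[ a=((K_u^2-\zeta)^{-1}u|u),\qquad c=((K_u^2-\zeta)^{-1}w|w),\qquad Z=\tfrac12(\lambda a+Q+c).\]
Then $\ell=\lambda a+Q-c$. With $Z_k=\frac12(\lambda_k\|u_k\|^2+\|w_k\|^2)$, we have
\begin{equation}\label{Zb}
Z=\sum_{k\in\K\cup\{\infty\}}\frac{Z_k}{\sigma_k^2-\zeta},\qquad b=\sum_{k\in\K\cup\{\infty\}}\frac{b_k}{\sigma_k^2-\zeta}.
\end{equation}
By \eqref{HK}, the resolvent $\mathcal R=(H_u^2-\zeta)^{-1}$ satisfies
\begin{equation}\label{res}
(\mathcal Ru|u)=\frac a{1+a},\qquad(\mathcal Rw|u)=\frac b{1+a},\qquad(\mathcal Rw|w)=c-\frac{bb^*}{1+a}.
\end{equation}
Since $w=H_uu$, the last quantity is also $Q+\zeta(\mathcal Ru|u)$. Therefore
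\begin{equation}\label{key0}
bb^*=(1+a)(c-Q-\zeta)+\zeta .
\end{equation}
Now $Z+\Delta=\lambda(1+a)$ and $Z-\Delta=c-Q-\zeta$. So \eqref{key0} is equivalent to the identity on which the paper is based:
\begin{equation}\label{key}
Z^2-\lambda bb^*=R .
\end{equation}
As $\sum b_k=\bar J$, it shows that $R=-|J|^2/\zeta+O(\zeta^{-2})$ at infinity.

\subsection{The flow on $\B_p$}

By \cite{Th1}, equation \eqref{quad} has a global flow on $BMO_+$. Solutions are continuous in $L^2$ and satisfy $\|u(t)\|_{BMO}\le C\|u_0\|_{BMO}$. For data in a bounded subset of $BMO_+$,
\begin{equation}\label{lip}
\|u(t)-\tilde u(t)\|\le e^{C|t|}\|u(0)-\tilde u(0)\| .
\end{equation}
We write $u^n\rightharpoonup v$ if $u^n$ is bounded in $BMO_+$ and converges to $v$ in $L^2$. The convergence then holds in every $L^q$, $q<\infty$. It follows that $\Pi(|u^n|^2)\to\Pi(|v|^2)$ in $L^2$, that $K_{u^n}\to K_v$ strongly, and that $\chi(K_{u^n}^2)\to\chi(K_v^2)$ strongly for continuous $\chi$. Every bounded sequence in $\B_p$ has a subsequence which converges in this sense.

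The next lemma adapts computations of \cite[Section 3]{Th3} to rough solutions.

\begin{lemma}\label{evol}
If $u_0\in\B_p$, then $u(t)\in\Lev(u_0)$ for all $t$. For $\zeta\notin\R$ and $k\in\K$,
\begin{equation}\label{ev}
\dot b=2i\bar JZ,\qquad\dot Z=i\lambda(\bar Jb^*-Jb),\qquad\dot\psi_k=2\eps_k\re(J\xi_k),\quad\text{where }\xi_k=\frac{\lambda_kb_k}{Z_k+|\ell_k|/2}.
\end{equation}
\end{lemma}

\begin{proof}
For smooth solutions we have the Lax equation and, by \cite[proof of Lemma 3.1]{Th3},
\begin{equation}\label{uw}
\dot u=B_uu-iJw,\qquad\dot w=B_uw+i\bar J(2Q+K_u^2)u .
\end{equation}
Since $B_u$ is skew-adjoint, we get $\dot a=i(\bar Jb^*-Jb)$, $\dot c=\lambda\dot a$ and $\dot b=2i\bar JZ$. This gives the first two equations, and $\dot\ell=0$. They extend to $u_0\in\B_p$ by polynomial approximation and \eqref{lip}. Singular values are lower semicontinuous for strong convergence, so the same approximation shows that those of $K_{u(t)}$ do not exceed those of $K_{u_0}$. Reversing time, they are equal.

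Apply $\chi(K_u^2)$ and $K_u\chi(K_u^2)$ to \eqref{uw}, where $\chi$ is a continuous cut-off isolating $\sigma_k^2$, and pass to the limit. Since $u_k$ and $w_k$ are colinear, we find that $h=u_k^\sharp$ and $\tilde h=K_uh$ satisfy, in $L^1(\T)$,
\[ \partial_th=(B_u+\eta)h,\qquad\partial_t\tilde h=(B_u+\bar\eta)\tilde h .\]
Here $\eta=-iJ\xi_k$ if $\eps_k=1$, and $\eta=i\overline{J\xi_k}$ if $\eps_k=-1$. The operator $B_u$ is given by the pointwise formula $B_uf=-iVf+iJ\bar z\,\overline{K_uf}$, with $V=2\re(\bar Ju)$. Put $\Phi(t)=\Psi_k|_{t=0}\exp\int_0^t(\bar\eta-\eta)$ and $r=\tilde h-\sigma_k\Phi h$. Using $|\Phi|=1$ on $\T$, we obtain
\[ \partial_tr=(\bar\eta-iV)r-i\sigma_kJ\bar z\Phi\,\bar r,\qquad r|_{t=0}=0 .\]
At almost every point of $\T$, this is a linear ordinary differential equation with locally integrable coefficients. Hence $r=0$, that is, $\Psi_k=\Phi$ at all times.
\end{proof}

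\section{The level sets and the spectral curve}\label{S3}

We fix $u_0\in\B_p$ with $J\ne0$, where $2\le p<\infty$, and we write $\Lev=\Lev(u_0)$.

\subsection{Reduction to the pair $(Z,b)$}

Let $\X$ be the set of all pairs $X=(Z,b)$ of the form \eqref{Zb}, with summable weights $Z_k\ge0$ and $b_k\in\C$, which satisfy \eqref{key}. Multiplying \eqref{key} by $(\sigma_k^2-\zeta)^2$ and letting $\zeta$ tend vertically to $\sigma_k^2$, we find
\begin{equation}\label{cas}
Z_k^2-\lambda_k|b_k|^2=\ell_k^2/4,\qquad k\in\K\cup\{\infty\}.
\end{equation}
Moreover $Z(-2Q)=\sqrt{R(-2Q)}$ does not depend on $X$. Computing it for $u_0$ gives
\begin{equation}\label{mass}
\sum Z_k/\lambda_k=Z(-2Q)=Q-\tfrac12\ell(-2Q)\ge Q/2 .
\end{equation}
The measures in \eqref{Zb} are thus uniformly bounded. Hence $\X$ is compact for locally uniform convergence on the Riemann sphere deprived of $0$ and of the $\sigma_k^2$. Let
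\[ \X^\circ=\{X\in\X\mid Z_k>0\text{ for all }k\in\K\}.\]
By \eqref{cas}, this is a condition on the indices of $\K_0$ only. By Lemma \ref{Bla}, each $u\in\Lev$ defines a point $X(u)\in\X^\circ$.

\begin{lemma}\label{weak}
Let $u^n\in\Lev$ and $u^n\rightharpoonup v$. Then $X(u^n)\to X(v)$ in $\X$. The positive eigenvalues of $K_v^2$ are the $\sigma_k^2$ such that $Z_k(v)>0$. For these $k$, the multiplicity is $m_k$ and $\Psi_k(u^n)\to\Psi_k(v)$. If $P^n$ is the spectral projector of $K_{u^n}^2$ associated with the remaining $\sigma_k^2$, then
\[ K_{u^n}(I-P^n)\longrightarrow K_v\quad\text{in }S_p .\]
\end{lemma}

\begin{proof}
The functions $a,b,c$ converge, so $v$ has the same $Q$ and $\ell$. The spectrum of $K_v^2$ is contained in that of $K_{u_0}^2$, and the eigenprojectors $P_k^n$ converge strongly to those of $K_v^2$. By Lemma \ref{Bla}, $\sigma_k^2$ is an eigenvalue of $K_v^2$ exactly when $Z_k(v)>0$. In that case we can pass to the limit in \eqref{Psi}, so $\Psi_k(u^n)\to\Psi_k(v)$. This Blaschke product has degree $m_k-1$, so the limit of $P_k^n$ has rank $m_k$, and $P_k^n$ converges in norm. Thus each $K_{u^n}P_k^n$ converges in $S_p$. We may sum over these $k$ because $\sum m_k\sigma_k^p<\infty$.
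\end{proof}

\begin{prop}\label{red}
The map $u\mapsto(X(u),(\psi_k))$ is a homeomorphism from $\Lev$ onto $\X^\circ\times\T^\K$.
\end{prop}

\begin{proof}
By Lemma \ref{weak}, it suffices to prove that it is bijective. Fix $X\in\X^\circ$ and the $\Psi_k$. By \eqref{cas}, there are square-summable scalar sequences $\mathbf u,\mathbf w$, indexed by $\K\cup\{\infty\}$, such that
\[ \lambda_k|\mathbf u_k|^2=Z_k+\ell_k/2,\qquad|\mathbf w_k|^2=Z_k-\ell_k/2,\qquad\mathbf w_k\bar{\mathbf u}_k=b_k .\]
By \eqref{mass}, $\|\mathbf u\|^2=Q$. Define $a$ and $c$ as in Section \ref{S2}, with $\operatorname{diag}(\sigma_k^2)$ in place of $K_u^2$. Then \eqref{key0} holds. So does \eqref{res}, with $\mathbf H=\operatorname{diag}(\sigma_k^2)+(\cdot|\mathbf u)\mathbf u$ in place of $H_u^2$.

The positive zeros and poles of $1+a$ alternate, the largest being a zero. By \eqref{res}, they must be the squares of the $H$-dominant and $K$-dominant values of any preimage $u$. At a pole, \eqref{cases} determines $\Psi^K$. At a zero $\rho^2$, formula \eqref{res} imposes $\gamma=-b(\rho^2)/\rho$, and there are two cases.
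\begin{itemize}
\item If $\rho$ is none of the $\sigma_k$, then \eqref{key0} gives $|\gamma|=1$. We must take $\Psi^H=\bar\gamma$.
\item If $\rho=\sigma_k$, then $\mathbf u_k=0\ne\mathbf w_k$, and \eqref{key0} gives $|b(\rho^2)|^2=\rho^2-|\mathbf w_k|^2a'(\rho^2)<\rho^2$. So $|\gamma|<1$, and we must take $\Psi^H=(z\Psi_k+\bar\gamma)/(1+\gamma z\Psi_k)$.
\end{itemize}
Proposition \ref{GG} yields exactly one $u$ with these data. It remains to check that it is a preimage.

Let $a_u,b_u,c_u$ be its generating functions. Both $1+a_u$ and $1+a$ map $\C_+$ to itself and tend to $1$ at infinity, and they have the same argument almost everywhere on $\R$. Hence $a_u=a$, and $Q(u)=Q$. Next, $b_u/(1+a)$ and $b/(1+a)$ are Cauchy transforms of measures carried by the positive zeros of $1+a$, because $u\perp\ker H_u$ and $\mathbf u\perp\ker\mathbf H$. Their residues agree by the choice of $\gamma$. Hence $b_u=b$, and $c_u=c$ by \eqref{key0}. So $u$ has the required $Z$, $b$ and $\ell$. By Lemma \ref{Bla}, it has the required $\sigma_k$, $\Psi_k$ and $m_k$.
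\end{proof}

\subsection{The Weyl function and the size of the gaps}

To $X\in\X$ we associate the matrix
\[ L=\begin{pmatrix}Z&-b^*\\ \lambda b&-Z\end{pmatrix},\qquad L^2=R\cdot I .\]
Note first that $R>0$ on $(-\infty,0)$. This is clear from \eqref{key} when $\lambda\le0$. For $-2Q<\zeta<0$, \eqref{cas} and \eqref{mass} give
\begin{equation}\label{low}
Z-\sqrt\lambda\,|b|\ge\sum\frac{Z_k}{\sqrt{\lambda_k}(\sqrt{\lambda_k}+\sqrt\lambda)}\ge\frac Q4,\qquad\text{hence}\quad R\ge\frac{Q^2}{16}.
\end{equation}
Let $\mathcal O=\C\setminus(\overline G\cup\{0\})$. Subscripts $\pm$ will denote boundary values from above and below.

\begin{lemma}\label{Weyl}
The function $R$ has a meromorphic square root $\mu$ in $\mathcal O$, positive on $(-\infty,0)$, such that $\im(\sqrt\lambda\,\mu)>0$ in $\C_+$. For $X\in\X$, the functions
\[ \xi=\frac{\lambda b}{Z+\mu},\qquad N=1-\frac{\xi\xi^*}\lambda=\frac{2\mu}{Z+\mu}\]
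are holomorphic in $\mathcal O$, and $|1-N|<1$. For $\zeta\notin\R$, we have $L\binom1\xi=\mu\binom1\xi$ and $|\xi|^2<|\lambda|$.
\end{lemma}

\begin{proof}
For $\zeta\notin[-2Q,\infty)$, write $\lambda=\kappa^2$ with $\im\kappa>0$, and put $\kappa_k=\sqrt{\lambda_k}$. A partial fraction expansion gives
\[ A:=\kappa\begin{pmatrix}Z&-\kappa b^*\\-\kappa b&Z\end{pmatrix}=A_0+\frac12\sum_{k,\pm}\frac1{\pm\kappa_k-\kappa}\begin{pmatrix}Z_k&\mp\kappa_k\bar b_k\\ \mp\kappa_kb_k&Z_k\end{pmatrix},\]
where $A_0$ is constant and Hermitian. By \eqref{cas}, the matrices in the sum are nonnegative, and $\im A$ is positive definite. If $\operatorname{diag}(1,-1)Ay=\eta y$ with $y\ne0$, then
\[ (|y_1|^2-|y_2|^2)\im\eta=\im(Ay|y)>0 .\]
So the eigenvalues $\pm\kappa\sqrt R$ are not real. Call $\kappa\mu$ the one in $\C_+$. Its eigenvector can be written $(1,\xi/\kappa)$ with $|\xi|<|\kappa|$. This means that $L\binom1\xi=\mu\binom1\xi$, and the second row gives the formula for $\xi$.

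We have $\mu>0$ on $(-\infty,-2Q)$, so $\mu^*=\mu$. By reflection, $\mu$ extends meromorphically to $\mathcal O$. The function $\xi$ is locally bounded, hence holomorphic, and the bound on $N$ follows from the maximum principle.
\end{proof}

\begin{prop}\label{gaps}
The finite endpoints of the gaps are simple zeros of $R$. The point $\sigma_k^2$ lies in $G$ if $k\in\K_0$, and in the interior of $E$ if $k\in\K\setminus\K_0$. Finally,
\begin{equation}\label{thin}
\int_Gx^{-3/2}\,dx<\infty .
\end{equation}
\end{prop}

\begin{proof}
The function $-1/(\sqrt\lambda\,\mu)$ maps $\C_+$ to itself. It is real on $(-2Q,0)$, and it stays bounded as $\zeta\to0^-$ by \eqref{low}. Its representing measure $\varsigma$ therefore satisfies $\int_{[0,1]}x^{-1}d\varsigma<\infty$. On $G$ we have $-R=x\lambda-\Delta^2\le x\lambda$, so the density of $\varsigma$ is
\[ \frac1{\pi\sqrt{-\lambda R}}\ge\frac1{\pi\lambda\sqrt x}.\]
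This proves \eqref{thin}. In particular $e_j>0$ for all $j$.

Since $\sqrt\lambda\,\mu$ maps $\C_+$ to itself, the positive zeros of $R$ have order at most two, and $R\ge0$ near a double zero. Near a point $\sigma_k^2$ with $\ell_k\ne0$, $R$ tends to $+\infty$. This gives the first assertion and the case $k\notin\K_0$.

Let $k\in\K_0$ and $X=X(u_0)$. Then $Z$ has a pole at $\sigma_k^2$, while $R$ is regular there. But $|1-N|<1$ means that $\re(Z/\mu)>0$ in $\C_+$. This forces $\mu_+(\sigma_k^2)$ to be non-zero and purely imaginary, so $R(\sigma_k^2)<0$.
\end{proof}

Near any $x\in\R\setminus\{0\}$, the restriction of $\xi$ to either half-plane is a bounded meromorphic function of $\zeta$ or of $\sqrt{\zeta-x}$. It is therefore continuous up to $\R\setminus\{0\}$. When $\ell_k\ne0$ we have $\mu\sim\frac12|\ell_k|/(\sigma_k^2-\zeta)$. Hence, with the notation of \eqref{ev},
\begin{equation}\label{xik}
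\xi_+(\sigma_k^2)=\xi_-(\sigma_k^2)=\xi_k\qquad(X\in\X^\circ,\ k\in\K).
\end{equation}

Let $n_j$ be the number of points $\sigma_k^2$ in $G_j$.

\begin{lemma}\label{args}
Let $X\in\X$. On $\overline{G_j}$, the function $b$ has no zero, and $\xi_\pm=\sqrt\lambda\,e^{i(\alpha\pm\beta)}$ for continuous real functions $\alpha,\beta$ such that
\[ \alpha(e_j)=\arg(-b(e_j)),\qquad d\alpha=d\nu,\qquad\beta(e_j)=0 .\]
The function $\beta$ is increasing, and in $G_j$ it takes values in $\pi\mathbb Z$ exactly at the poles of $Z$. Moreover,
\begin{equation}\label{Widom}
|\nu|(G_j)\le\pi(1+n_j),\qquad\sum_{j\ne0}(1+n_j)\,d_j^{3/2}\le C\sum_{k\in\K}\sigma_k^3 .
\end{equation}
\end{lemma}

\begin{proof}
In $G_j$ we have $\lambda|b|^2=Z^2-R>0$. At an endpoint $\lambda|b|^2=Z^2$, and if both sides vanished, $R$ would have a multiple zero. So $b$ has no zero on $\overline{G_j}$.

On $G_j$ we have $\xi_\pm=\lambda b/(Z\pm i\sqrt{-R})$, hence $|\xi_\pm|^2=\lambda$. We may define $\alpha$ and $\beta$ with $\beta(e_j)=0$, and then
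\[ e^{2i\alpha}=b/\bar b,\qquad\cot\beta=-Z/\sqrt{-R}.\]
In particular $d\alpha=d\nu$. Since $|\xi|^2<|\lambda|$ off the real axis, Hopf's lemma and the Cauchy--Riemann equations give $(\alpha+\beta)'>0>(\alpha-\beta)'$. Thus $|\alpha'|<\beta'$. It follows that $Z(e_j)<0$, which gives $\alpha(e_j)$, and that $|\nu|(G_j)\le\sup\beta\le\pi(1+n_j)$.

Now take $X=X(u_0)$ and $j\ne0$. Then $\beta(d_j)=\pi(1+n_j)$, so $Z$ has $1+n_j$ zeros in $G_j$. The zeros of $Z$ interlace with its poles, so the $k$-th largest is at most $\sigma_k^2$. Since $d_j/e_j$ is bounded by \eqref{thin}, the last estimate follows.
\end{proof}

\section{Potential theory near the accumulation point}\label{S4}

Every point of $E$ lies in a non-degenerate interval contained in $E$. So $\Omega$ is regular for the Dirichlet problem, and harmonic measure has no atoms. Let $\mathcal P[\phi]$ denote the Poisson integral of $\phi$ in both half-planes. We call a function $v\ge0$ \emph{dominated} if $v\le\mathcal P[\phi]$ off the real axis, for some $\phi\in L^1(dx/(1+x^2))$.

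\begin{lemma}\label{PL}
Let $v\ge0$ be continuous and subharmonic in $\C\setminus\{0\}$, and dominated. Assume that the set $A=\{x\in[-1,1]\setminus\{0\}\mid v(x)>0\}$ satisfies $\int_Adx/|x|<\infty$. Then $v(\zeta)=O(|\zeta|)$ as $\zeta\to0$. If $A\subset G$, then $v(x)=O(x^{3/2})$ as $x\to0^+$.
\end{lemma}

\begin{proof}
The function $v-\mathcal P[v]-\mathcal P[(\phi-n)^+]$ is subharmonic and bounded above in each half-plane. Its upper limits on $\R\setminus\{0\}$ are nonpositive, so it is nonpositive. Letting $n\to\infty$ gives $v\le\mathcal P[v]$. Averaging this inequality over the disc of centre $\zeta$ and radius $r$, we get
\begin{equation}\label{mean}
v(\zeta)\le C\int_\R\frac{r\,v(y)\,dy}{r^2+|\zeta-y|^2},\qquad |\im\zeta|/2\le r\le|\zeta|/2,\quad r>0.
\end{equation}
Put $I_\epsilon=\int v(y)(\epsilon^2+y^2)^{-1}dy$. With $r=|\zeta|/2$, \eqref{mean} gives $v(\zeta)\le C|\zeta|I_{|\zeta|}$. Since $x^2(\epsilon^2+y^2)\le(x^2+y^2)(\epsilon^2+x^2)$, we deduce that
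\[ \frac{v(x)}{\epsilon^2+x^2}\le\frac{CI_\epsilon}{|x|},\qquad x\in\R\setminus\{0\}.\]
Choose $\delta$ such that $C\int_{A\cap[-\delta,\delta]}dx/|x|\le\frac12$. Integrating, we find $I_\epsilon\le2\int_{|y|>\delta}v(y)y^{-2}dy$ for all $\epsilon>0$. Hence $I_0<\infty$, and $v(\zeta)\le CI_0|\zeta|$.

Assume now that $A\subset G$, and let $V(x)=\sup_{(0,x]}v$. Use \eqref{mean} with $\zeta=x$ and $r=x^{3/2}$. The points $y\notin[x/2,2x]$ contribute at most $CI_0x^{3/2}$. The others contribute $o(1)V(2x)$, because $G\cap[x/2,2x]$ has measure $o(x^{3/2})$ by \eqref{thin}. Thus $V(x)\le Cx^{3/2}+\frac14V(2x)$ for small $x$. As $2^{3/2}<4$, iteration gives $V(x)=O(x^{3/2})$.
\end{proof}

The following consequence will be used twice.

\begin{lemma}\label{rigid}
Let $F$ be holomorphic in $\C_+$ and continuous up to $\R\setminus\{0\}$, with $F(-2Q)=0$. Assume that $F$ is real on $E\setminus\{0\}$, that $\re F$ is constant on each gap, and that $|\im F|$ is dominated and bounded near infinity. Then $F=0$.
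\end{lemma}

\begin{proof}
By reflection, the even extension of $\im F$ is harmonic in $\Omega$. Its modulus satisfies the assumptions of Lemma \ref{PL}. Hence it is bounded and vanishes on $E$, so it is zero.
\end{proof}

Let $\mathcal M$ be $\re\sqrt\zeta$ minus the bounded harmonic function in $\Omega$ with the same values on $E$. Then $0<\mathcal M\le\re\sqrt\zeta$ in $\Omega$, so $\mathcal M$ is dominated, and $\mathcal M(x)=O(x^{3/2})$ by Lemma \ref{PL}. The function $\Theta$ of the introduction has imaginary part $\mathcal M$. By reflection, $\Theta$ is continuous up to $\R\setminus\{0\}$, and $\re\Theta$ is constant on each gap.

For $x\in G$ and $\zeta\in\overline{\C_+}\setminus\{x\}$, define
\[ \mathcal G(\zeta,x)=\Lambda_\zeta(x)-\int_E\Lambda_\zeta(y)\,\omega(x,dy),\qquad\Lambda_\zeta(y)=-i\log(\zeta-y)+\pi\mathbf 1_{y<-2Q},\]
with arguments in $[0,\pi]$. Since $\Omega\subset\C\setminus\R_-$, a harmonic function of logarithmic growth is the integral of its boundary values against $\omega$. Therefore $\im\mathcal G=g$. By inspection,
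\[ |\re\mathcal G|\le2\pi,\qquad\mathcal G(-2Q,x)=0,\qquad\re\mathcal G(y,x)=\pi h_y(x)\quad(y>0).\]

\begin{lemma}\label{Green}
For each $\delta>0$, we have $|\mathcal G(\zeta,x)|\le C_\delta\,x^{3/2}$ when $|\zeta|\ge2\delta$ and $x\in G\cap(0,\delta)$.
\end{lemma}

\begin{proof}
The function $\mathcal G(\zeta,\cdot)$ extends harmonically to $\Omega\cap\{|x|<\delta\}$, and vanishes on $E$. It is bounded there by an absolute constant, because $g$ is smaller than the Green function of $\C\setminus\R_-$. Choose $\delta'\in(0,\delta)$ in the interior of $E$. On the circle $|x|=\delta'$, we have $|\mathcal G(\zeta,x)|\le C|\im x|$ by reflection, and $\mathcal M(x)\ge C^{-1}|\im x|$. By the maximum principle, $|\mathcal G(\zeta,\cdot)|\le C^2\mathcal M$ inside this circle.
\end{proof}

\section{Linearization of the flow}\label{S5}

In this section and the next one we assume $p\le3$, so that $\sum\sigma_k^3<\infty$.

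\subsection{Continuity of the coordinates}

For $X\in\X$, set
\[ f(\zeta)=\frac1{2\pi}\int\mathcal G(\zeta,x)\,d\nu(x).\]
The density of $\nu$ is bounded on each gap, and is $O(x^{-2})$ at infinity. By \eqref{Widom} and Lemma \ref{Green}, the integral converges absolutely near $x=0$, uniformly for $X\in\X$ and $|\zeta|\ge\delta$. Hence $f$ is holomorphic in $\C_+$, continuous up to $\R\setminus\{0\}$ and bounded away from the origin. It is real on $E\setminus\{0\}$, and $f(-2Q)=0$. Each $g(\cdot,x)$ is the Poisson integral of its values on $\R$, so $|\im f|$ is dominated, by Tonelli's theorem.

In particular, the integrals \eqref{coord} converge. For $y\in G_j$ we have $h_y=h_{e_j}-\mathbf 1_{(e_j,y)}$. Thus, on $\X^\circ$,
\begin{equation}\label{coordf}
\theta_j=\alpha+2\re f\ \text{ on }\overline{G_j},\qquad\varphi_k=\eps_k\psi_k+2\re f(\sigma_k^2),\qquad\tau_l=2\im f(\sigma_l^2).
\end{equation}

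\begin{lemma}\label{cont}
Let $X^n\in\X^\circ$ converge to $X\in\X$. Let $h$ be a bounded Borel function on $G$ with $h(x)=O(x^{3/2})$.
\begin{enumerate}
\item For $l\in\K_0$, the sequence $\tau_l(X^n)$ is bounded if $Z_l(X)>0$, and $|\tau_l(X^n)|\to\infty$ otherwise.
\item If $X\in\X^\circ$, then $\int h\,d\nu^n\to\int h\,d\nu$ and $(\theta,\tau)(X^n)\to(\theta,\tau)(X)$.
\item Assume that $\tau_l(X^n)\to\pm\infty$ for all $l\in\K_0$, with a common sign, and that $h$ is continuous on $G$. Then
\[ \int h\,d\nu^n\longrightarrow\int h\,d\nu\pm\pi\sum_{l\in\K_0}h(\sigma_l^2).\]
\end{enumerate}
\end{lemma}

\begin{proof}
The contributions of small neighbourhoods of $0$ and $\infty$ are uniformly small. Since $b$ has no zero on $\overline{G_j}$, the densities of $\nu^n$ converge uniformly on the remaining part of $G$, except perhaps near finitely many points $\sigma_l^2$.

On a small disc around such a point, $(\sigma_l^2-\zeta)b^n$ converges uniformly. If $Z_l(X)>0$, the limit does not vanish at $\sigma_l^2$, and the densities again converge uniformly. If $Z_l(X)=0$, the limit has a simple zero at $\sigma_l^2$. By Hurwitz's theorem,
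\[ (\sigma_l^2-\zeta)b^n=(\zeta_n-\zeta)\tilde b^n,\qquad\zeta_n\to\sigma_l^2,\qquad\tilde b^n\to b\ \text{ uniformly}.\]
Here $\zeta_n\notin\R$, by Lemma \ref{args} and because $X^n\in\X^\circ$. Near $\sigma_l^2$, the density of $\nu^n-\nu$ is therefore
\[ \frac{\im\zeta_n}{|x-\zeta_n|^2}+o(1).\]
The first term is a Poisson kernel of mass $\pi\operatorname{sgn}\im\zeta_n$ which concentrates at $\sigma_l^2$, where $g(\sigma_l^2,\cdot)$ tends to $+\infty$. Hence $|\tau_l(X^n)|\to\infty$, and $\tau_l(X^n)$ has the sign of $\im\zeta_n$ for large $n$. The three statements follow.
\end{proof}

\subsection{Evolution of the coordinates}

Let $u$ be a solution in $\Lev$, and let $f_t$ be the function attached to $X(u(t))$. From \eqref{ev} and $\lambda bb^*=Z^2-\mu^2$, we obtain the Riccati equation
\[ \dot\xi=i\bar J\lambda+iJ\xi^2 .\]
By dominated convergence it also holds for the boundary values. On the gaps it reads $\dot\xi_\pm=2i\re(J\xi_\pm)\,\xi_\pm$. Set $Y=\frac12(J\xi+\bar J\xi^*)$ in $\C_+$. This function is real on $E\setminus\{0\}$ and vanishes at $-2Q$. On each gap, for a suitable choice of branch,
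\[ \alpha(t)-\alpha(0)=2\re\int_0^tY\,dt' .\]
At infinity we have $\lambda b=-\bar J+O(\zeta^{-1})$ and $Z+\mu=|J|(-\zeta)^{-1/2}+O(\zeta^{-1})$. Hence $Y-i|J|\sqrt\zeta$ is bounded in $\C_+$, uniformly in time. In view of \eqref{coordf}, Lemma \ref{rigid} applies to the difference of the two sides of
\begin{equation}\label{lin}
f_t-f_0+\int_0^tY\,dt'=t|J|\,\Theta ,
\end{equation}
and proves this identity.

At $e_j$, \eqref{lin} gives the evolution of $\theta_j$. By \eqref{xik} and \eqref{ev}, we have $2Y(\sigma_k^2)=2\re(J\xi_k)=\eps_k\dot\psi_k$. So the real and imaginary parts of \eqref{lin} at $\sigma_k^2$ give the evolution of $\varphi_k$ and, for $k\in\K_0$, that of $\tau_k$. In the latter case $\mathcal M(\sigma_k^2)>0$, because $\sigma_k^2\in G$.

\subsection{Injectivity}

\begin{prop}\label{inj}
The map $(\theta,\tau)$ is injective on $\X^\circ$.
\end{prop}

\begin{proof}
Extend $f$ to $\mathcal O$ by $f^*=f$, and consider
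\[ W=N^{-1/2}\begin{pmatrix}1&\xi^*/\lambda\\ \xi&1\end{pmatrix}\begin{pmatrix}e^{if}&0\\0&e^{-if}\end{pmatrix},\]
with the principal square root. This matrix is holomorphic in $\mathcal O$ and has determinant $1$. At $\zeta=-2Q$ it is upper triangular with unit diagonal.

Consider an interval of $G_j$ on which $n\pi<\beta<(n+1)\pi$. There $(\xi^*)_\pm=\lambda/\xi_\mp$ and $N_\pm=1-e^{\pm2i\beta}$, so $N_+^{-1/2}=i(-1)^ne^{-i\beta}N_-^{-1/2}$. Using \eqref{coordf}, we get
\[ W_+=i(-1)^n\,W_-\begin{pmatrix}0&\lambda^{-1/2}e^{-i\theta_j}\\ \lambda^{1/2}e^{i\theta_j}&0\end{pmatrix}.\]
By Lemma \ref{args}, the intervals and the integers $n$ are the same for all points of $\X^\circ$.

Let $X$ and $\tilde X$ have the same coordinates, and put $T=\tilde WW^{-1}$. Then $T$ has no jump across these intervals. We show that its isolated singularities are removable.

\emph{Endpoints of gaps.} At such a point $e$, we have $|N|\asymp|\zeta-e|^{1/2}$. So $T=O(|\zeta-e|^{-1/2})$.

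\emph{The points $\sigma_l^2$, $l\in\K_0$.} Here $|N|\asymp|\zeta-\sigma_l^2|$, so $T$ has at most a simple pole. By \eqref{xik}, the limit from above of $(N\tilde N)^{1/2}T$ is
\[ \Big(e^{i(\tilde f-f)}-\frac{\xi_l}{\tilde\xi_l}\,e^{-i(\tilde f-f)}\Big)\begin{pmatrix}1\\ \tilde\xi_l\end{pmatrix}\begin{pmatrix}1&-1/\xi_l\end{pmatrix}.\]
This limit is zero, because at $\sigma_l^2$ the number $\xi_le^{2if}=\sqrt{\lambda_l}\,e^{i\beta+i\theta_j-\tau_l}$ is the same for $X$ and $\tilde X$.

\emph{The origin.} For $\epsilon>0$, let $v=\log^+(|\zeta|\,\|T\|/\epsilon)$. This function is subharmonic in $\C\setminus\{0\}$, and
\[ v\le C_\epsilon+C\log(1+|\zeta|)+\tfrac12\log|2/N|+\tfrac12\log|2/\tilde N|+|\im f|+|\im\tilde f| .\]
The positive harmonic function $\log|2/N|$ has a bounded conjugate, so it is a Poisson integral. Hence $v$ is dominated. On $E$ near $0$, we have $0<N\le1$ and $\|T\|\le C(1/N+1/\tilde N)$. The right-hand side is integrable there, since $\re(1/N)$ is a positive harmonic function in $\C_+$. So, for small $\delta$,
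\[ \int_{\{v>0\}\cap[-\delta,\delta]}\frac{dx}{|x|}\le\int_{G\cap[0,\delta]}\frac{dx}x+\frac1\epsilon\int_{E\cap[-\delta,\delta]}\|T\|\,dx<\infty .\]
Lemma \ref{PL} gives $\limsup_{\zeta\to0}|\zeta|\,\|T\|\le\epsilon$. As $\epsilon$ is arbitrary, the singularity is removable.

Thus $T$ is entire. At infinity $N\to2$ and $f$ is bounded, so $T=O(|\zeta|^{1/2})$ and $T_{12}=O(|\zeta|^{-1/2})$. Therefore $T$ is constant and $T_{12}=0$. Evaluating at $-2Q$ gives $T=I$. Hence $\tilde\xi=\xi$ and $\tilde N=N$, and these functions determine $Z$ and $b$.
\end{proof}

\subsection{B\"acklund transformations and surjectivity}

Let $x\in G$ be different from all the $\sigma_k^2$, and let $|q|^2=1/(x+2Q)$. The matrix
\[ D_q=\begin{pmatrix}1&-q\\-\lambda\bar q&1\end{pmatrix}\]
has determinant $d=1-\lambda|q|^2=(x-\zeta)/(x+2Q)$. The matrix $\tilde L=D_qLD_q^{-1}$ has the same form as $L$, with
\begin{equation}\label{Back}
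\tilde Z=\frac{(1+\lambda|q|^2)Z-\lambda(qb+\bar qb^*)}d,\qquad\tilde b=\frac{b-2\bar qZ+\lambda\bar q^2b^*}d .
\end{equation}
These functions satisfy \eqref{key} and vanish at infinity. By Liouville's theorem they have the form \eqref{Zb}, with possibly one more simple pole at $x$. The new weights satisfy
\[ d(\sigma_k^2)\tilde Z_k=(1+\lambda_k|q|^2)Z_k-2\lambda_k\re(qb_k).\]
By \eqref{cas}, it follows that
\begin{equation}\label{sign}
d(\sigma_k^2)\,\tilde Z_k\ \text{ has the sign of }Z_k .
\end{equation}
If $q=1/\xi_\pm(x)$, then $\ker D_q(x)$ is an eigenspace of $L(x)$. In that case the numerators in \eqref{Back} vanish at $x$, and there is no additional pole.

\begin{lemma}\label{trans}
Let $x$ be larger than $e_0$ and than all the $\sigma_k^2$. Then the image of $\X^\circ$ under $(\theta,\tau)$ is invariant under translation by $\pm\Gamma(x)$, where
\[ \Gamma(x)=\big((\pi h_{e_j}(x))_{j\in\mathcal J},\ (g(\sigma_l^2,x))_{l\in\K_0}\big).\]
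\end{lemma}

\begin{proof}
Let $X\in\X^\circ$ and $q=1/\xi_+(x)$. Then $\tilde X\in\X^\circ$, by \eqref{sign}. Since $D_q$ maps eigenvectors of $L$ to eigenvectors of $\tilde L$,
\[ \tilde\xi=\frac{\xi-\lambda\bar q}{1-q\xi},\qquad(1-q\xi)(1+q\tilde\xi)=d .\]
So $1-q\xi$ and its boundary values vanish only at $x+i0$, and this zero is simple. Define in $\C_+$
\[ Y=\frac i2\log\frac{1-q\xi}{1-\bar q\xi^*},\qquad Y(-2Q)=0 .\]
This function is real on $E\setminus\{0\}$, and also at the $\sigma_l^2$ by \eqref{xik}. The sum $Y+\frac12\mathcal G(\cdot,x)$ is continuous at $x$, and its imaginary part is bounded.

On the gaps we have $\tilde\xi_\pm/\xi_\pm=(1-\overline{q\xi_\pm})/(1-q\xi_\pm)$, and $|q\xi|<1$ on $[-2Q,x)$. Hence $\tilde\alpha=\alpha+2\re Y$ on $G\cap(0,x)$. The same relation holds on $(x,\infty)$ up to a constant. Lemma \ref{rigid} now gives
\[ \tilde f-f+Y+\tfrac12\mathcal G(\cdot,x)=0 .\]
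Evaluating at $e_j$ and at $\sigma_l^2$, we find $(\tilde\theta,\tilde\tau)=(\theta,\tau)-\Gamma(x)$. For $q=1/\xi_-(x)$, it is $1-\bar q\xi^*$ which vanishes at $x+i0$, and we get the opposite sign.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
Suppose that a finite linear combination of the components of $\Gamma$ is constant for large $x$. It is the restriction of a combination of the functions $\omega(\cdot,[-2Q,e_j])$ and $g(\sigma_l^2,\cdot)$. This combination is harmonic and symmetric with respect to $\R$, so its gradient vanishes on an interval, and it is constant in $\Omega$. The logarithmic singularities show that the coefficients of the Green functions vanish. The boundary values on $(-\infty,-2Q)$ and just to the left of each $e_j$ then show that the other coefficients vanish too.

Consequently, for any choice of $n$ coordinates, the vectors $\Gamma'(x)$ span $\R^n$. By the inverse function theorem, the sums $\Gamma(x_1)+\dots+\Gamma(x_n)$ cover an open subset of $\R^n$, so the $\Gamma(x)$ generate the group $\R^n$. By Lemma \ref{trans}, the image of $(\theta,\tau)$ is dense in $\T^{\mathcal J}\times\R^{\K_0}$.

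By Lemma \ref{cont} and the compactness of $\X$, the map $(\theta,\tau)$ is continuous and proper on $\X^\circ$. It is injective by Proposition \ref{inj}. It is therefore a homeomorphism onto $\T^{\mathcal J}\times\R^{\K_0}$. Finally, $\varphi_k-\eps_k\psi_k$ is a continuous function of $X$, and we conclude by Proposition \ref{red} and \eqref{lin}.
\end{proof}

\section{Asymptotic almost periodicity}\label{S6}

Along a solution, $\tau_l\to+\infty$ as $t\to+\infty$ for every $l\in\K_0$. By Lemmas \ref{cont}(i) and \ref{weak}, every cluster point of $u(t)$ in $L^2$ belongs to $\Lev^\flat$. So $\Lev^\flat$ is not empty. It has the same function $R$ as $\Lev$. By Theorem \ref{T1} it is a torus, on which the angles move with the same speeds as on $\Lev$. The series in \eqref{shift} converge by Lemma \ref{Green}. Hence \eqref{shift} defines two maps $\mathcal W_\pm:\Lev\to\Lev^\flat$, $u\mapsto v_\pm$, which commute with the flow.

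\begin{prop}\label{wave}
Let $u^n\in\Lev$ satisfy $\tau_l(u^n)\to\pm\infty$ for all $l\in\K_0$, with a common sign. Let $v^n=\mathcal W_\pm u^n$, and let $P^n$ be the spectral projector of $K_{u^n}^2$ associated with the $\sigma_l^2$, $l\in\K_0$. Then
\[ \|u^n-v^n\|+\|K_{u^n-v^n}-K_{u^n}P^n\|_{S_p}\longrightarrow0 .\]
\end{prop}

\begin{proof}
Passing to a subsequence, we may assume that $u^n\rightharpoonup v$ and that $v^n\to\tilde v$ in $\B_p$. As above, $v\in\Lev^\flat$. Apply Lemma \ref{cont}(iii) to $h_{e_j}$, and to $h_{\sigma_k^2}$ for $k\notin\K_0$. Together with Lemma \ref{weak}, it shows that $v$ and $\tilde v$ have the same angles. Hence $v=\tilde v$, and the last assertion of Lemma \ref{weak} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
Set $v_\pm(t)=\mathcal W_\pm u(t)$. These are solutions. They are almost periodic, being continuous images of linear flows on a torus. Proposition \ref{wave} gives the convergence in $L^2$, as well as (ii). Uniqueness holds because an almost periodic function which tends to $0$ at $+\infty$ or at $-\infty$ vanishes. If $\K_0$ is empty, then $u=v_\pm$. Otherwise (ii) shows that the orbit is not relatively compact.

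It remains to prove (iii), for $n\geq 1$. By (ii), the $(n+1)$-th singular value of $K_{u-v_\pm}$ tends to $0$. By the Adamyan--Arov--Krein theorem \cite{AAK}, this number is the distance in operator norm to the Hankel operators of rank at most $n$. So there are rational functions $r=r(t)$, vanishing at $z=0$, such that $K_r$ has rank at most $n$ and $\|K_{u-v_\pm-r}\|\to0$. Let $P$ be the projector of Proposition \ref{wave}. Then $K_r-K_uP$ tends to $0$ in norm and has rank at most $2n$, so it tends to $0$ in $S_p$. Thus $u-v_\pm-r\to0$ in $\B_p$, and $\|r\|\to0$.

For large $|t|$, the operator $K_r$ has $n$ singular values bounded away from $0$. By Kronecker's theorem, $r=A/B$ with $B=\prod_{i=1}^n(1-p_iz)$ and $\deg A\le n$, and $\Ran K_r$ contains each $(1-p_iz)^{-1}$. The projection of $1$ onto $\Ran K_r$ therefore has norm at least $(1-|p_i|^2)^{1/2}$, and at most $C\|K_r1\|\le C\|r\|$. Hence $|p_i|\to1$. Since $\|A\|\le2^n\|r\|$, the value $r(\infty)$ tends to $0$. We subtract this constant, perturb the $p_i$ slightly to make them distinct, and expand in partial fractions.
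\end{proof}

\section{Generic data and the threshold $p=3$}\label{S7}

\subsection{Generic level sets are compact}

Call $u$ \emph{regular of order $n$} if $H_u$ and $K_u$ have rank $n$ and their $2n$ positive singular values are distinct. Regular functions are dense in $H^{1/2}_+$ \cite{GG10,GG12}, hence in $\B_p$. We may require their order to be large, since symbols of bounded rank form a closed set with empty interior.

For a regular $u$, let $\rho_i$ be the $H$-dominant values, and let $\gamma_i$ be the unimodular numbers given by Lemma \ref{Bla}. By \eqref{res},
\[ \bar J=\sum_i\rho_i\gamma_i\|u_i^H\|^2,\qquad\frac{b_k}{\|u_k\|^2}=\sum_i\frac{\rho_i\gamma_i\|u_i^H\|^2}{\rho_i^2-\sigma_k^2},\qquad\ell_k=\lambda_k\|u_k\|^2-\frac{|b_k|^2}{\|u_k\|^2}.\]
The norms appearing here depend only on the singular values. If the order is at least two, $|J|^2$ and the $\ell_k$, $k\in\K$, are thus non-constant trigonometric polynomials in the arguments of the $\gamma_i$. By the inverse formula of \cite{GG17}, $u$ depends continuously on the $\gamma_i$. Hence the set $\mathscr D$ of regular functions with $J\ne0$ and $\K_0=\emptyset$ is dense in $\B_p$.

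Let $U_n$ be the set of $u\in\B_p$ such that $J\ne0$, the $n$ largest eigenvalues of $K_u^2$ are positive and simple, and $\ell_1\cdots\ell_n\ne0$. It is open, and it is dense by what precedes. On $\bigcap U_n$ we have $\K_0=\emptyset$, so $\X^\circ=\X$, and the level sets are compact by Proposition \ref{red}. Together with Theorem \ref{T2}, this proves Theorem \ref{T3}, except for (ii).

\subsection{Adding an eigenvalue in a gap}

\begin{lemma}\label{add}
Let $v\in\B_p$ with $J\ne0$, and let $x\in G$ be different from all the $\sigma_k^2$. Add to the conserved data of $v$ the simple eigenvalue $x$, with vanishing associated $\ell$. Then the resulting level set is not empty.
\end{lemma}

\begin{proof}
Apply \eqref{Back} to $X(v)$ with $q=1/\xi_+(x)$. We obtain a pair $(\tilde Z,\tilde b)$ which is regular at $x$. Apply \eqref{Back} again, with a parameter $q'$ of the same modulus. By \eqref{sign}, used twice, the weights at the $\sigma_k^2$ recover their signs. The weight at the new pole $x$ is a positive multiple of
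\[ \tilde Z(x)-(x+2Q)\re\big(q'\tilde b(x)\big).\]
Since $R(x)<0$, we have $(x+2Q)|q'\tilde b(x)|>|\tilde Z(x)|$. So this weight is positive for a suitable $q'$. The new pair satisfies \eqref{key}, and the value $Z(-2Q)$ is unchanged. The construction in the proof of Proposition \ref{red} now gives the required function.
\end{proof}

\subsection{Failure of almost periodicity for $p>3$}

The idea is that an eigenvalue placed in a gap near $\epsilon$ can shift the phase of $J$ by about $\epsilon^{3/2}$, while it adds only about $\epsilon^{p/2}$ to $\|K_u\|_{S_p}^p$.

\begin{prop}\label{big}
Let $p>3$. The rational data $u_0$ such that $|J(v_+(0))-J(v_-(0))|>\frac32|J(u_0)|>0$ are dense in $\B_p$.
\end{prop}

\begin{proof}
Fix $u_*\in\mathscr D$, of order $n_*$, and let $v=u_*+\sqrt\epsilon$ with $\epsilon>0$ small. Constants below may depend on $u_*$, but not on $\epsilon$.

\emph{A small gap.} We have $K_v=K_{u_*}$, and $v$ still satisfies $J\ne0$ and $\K_0=\emptyset$. The range of $K_{u_*}$ is that of $H_{u_*}$. It contains $u_*$, and it consists of rational functions vanishing at infinity, so it does not contain $1$. Hence $\|v_\infty\|^2\asymp\epsilon$. By \eqref{HK}, $w=H_v^2(1)=K_v^2(1)+(1|v)v$, so
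\[ \ell_\infty(v)=\|v_\infty\|^2\big(2Q-|(v|1)|^2\big)\asymp\epsilon .\]
On a fixed disc around $0$, the function $\Delta+\ell_\infty/(2\zeta)$ converges uniformly to the function $\Delta$ of $u_*$. The latter does not vanish at $0$, by \eqref{low}. So $\Delta$ has a real zero $x_\epsilon$ with $|x_\epsilon|\asymp\epsilon$, and $|\Delta(\zeta)|\asymp|\zeta-x_\epsilon|/|\zeta|$ near $0$. As $R(x_\epsilon)\to0$, \eqref{low} forces $x_\epsilon>0$. Since $R=\Delta^2-\zeta\lambda$, the point $x_\epsilon$ lies in a gap $G_*$ of length $\asymp\epsilon^{3/2}$.

On $G_*$ we have $-h_{e_0}=\omega(\cdot,(-\infty,-2Q))$. This function is positive and harmonic in $\Omega$. By comparison with the half-plane, it is at least $C^{-1}|\im\zeta|$ near $0$. Harnack's inequality in the disc of diameter $G_*$ gives
\begin{equation}\label{mid}
-h_{e_0}\ge C^{-1}\epsilon^{3/2}\quad\text{at the midpoint of }G_* .
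\end{equation}

\emph{The phase of $J$.} On $\Lev(v)$, the relation $-b(x)\sim\bar J/x$ at $+\infty$ gives
\[ \arg\bar J=\theta_0+F(\theta),\qquad F=\int(\mathbf 1_{G_0}-h_{e_0})\,d\nu .\]
By Lemma \ref{cont} and Theorem \ref{T1}, $F$ is a continuous real function on $\T^{\mathcal J}$. Each bounded gap contains one of the $n_*$ zeros of $Z$, so $|F|\le\pi(n_*+1)$ by \eqref{Widom}. For an integer $n$ and $x\in G_*$, put
\[ \theta^x_j=\theta_j(v)-2\pi n\,h_{e_j}(x),\qquad\Phi(x)=-2\pi n\,h_{e_0}(x)+F(\theta^x)-F(\theta(v)).\]
At the left endpoint of $G_*$, each $h_{e_j}$ tends to an integer, and $h_{e_0}$ tends to $0$. So $\Phi$ tends to $0$ there. By \eqref{mid}, we can choose $n\le C\epsilon^{-3/2}$ such that $\Phi>\pi$ at the midpoint. Then $\Phi(x)=\pi$ for some $x\in G_*$.

\emph{Conclusion.} Choose distinct points $x_1,\dots,x_n\in G_*$ very close to $x$, and add them to the spectrum of $K_v^2$ by Lemma \ref{add}. The resulting level set consists of rational functions, so Theorems \ref{T1} and \ref{T2} apply to it. It contains functions $u_0$ with $\mathcal W_-u_0=v$ and with arbitrary coordinates $\tau_l$. By \eqref{shift}, $\theta(\mathcal W_+u_0)$ is as close as we wish to $\theta^x$. So $J(v_+(0))$ is as close as we wish to $-J(v_-(0))$. Taking the $\tau_l$ negative and large, Proposition \ref{wave} gives
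\[ \|u_0-v\|_{\B_p}\le2\Big(\sum_{l=1}^nx_l^{p/2}\Big)^{1/p}\le C\epsilon^{(p-3)/(2p)} .\]
This tends to $0$ with $\epsilon$, and so does $\|v-u_*\|_{\B_p}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}(ii)]
Let $\mathscr N$ be the set of $u_0\in\B_p$ with the following property: for every integer $m\ge1$, there are times $t_1,t_2,t$ such that
\[ \|u(t_1)-u(t_2)\|<1/m,\qquad|J(u(t_1+t))-J(u(t_2+t))|>|J(u_0)| .\]
By \eqref{lip}, it is a $G_\delta$ set.

If $u$ is almost periodic in $L^2$, then $u_0\notin\mathscr N$. Indeed, otherwise $u(t_1+\cdot)$ and $u(t_2+\cdot)$ would converge uniformly along a subsequence of $m$. The two limits agree at time $0$, hence at all times by \eqref{lip}. This is impossible, since $J$ is uniformly continuous for the $L^2$ distance on bounded subsets of $BMO_+$.

Finally, the data of Proposition \ref{big} belong to $\mathscr N$. Since the pair $(v_+,v_-)$ is almost periodic, there are arbitrarily large times $T$ with $|J(v_+(T))-J(v_-(T))|>\frac32|J|$. Fix such a large $T$ and a large negative $t_1$. Then choose $S\gg T$ such that $v_-(\cdot-S)$ is uniformly close to $v_-$. Set $t_2=t_1-S$ and $t=T-t_1$. By Theorem \ref{T2}, both $u(t_1)$ and $u(t_2)$ are close to $v_-(t_1)$ in $L^2$. On the other hand, $u(t_1+t)$ is close to $v_+(T)$, and $u(t_2+t)$ is close to $v_-(T)$.

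So $\mathscr N$ is dense, and $\mathscr N\cap\bigcap U_n$ is the required dense $G_\delta$ set.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AAK} V. M. Adamyan, D. Z. Arov and M. G. Krein. Analytic properties of Schmidt pairs for a Hankel operator and the generalized Schur--Takagi problem. \emph{Math. USSR Sb.} 15 (1971).

\bibitem{Be} M. Benedicks. Positive harmonic functions vanishing on the boundary of certain domains in $\R^n$. \emph{Ark. Mat.} 18 (1980).

\bibitem{BE} A. Biasi and O. Evnin. Turbulent cascades in a truncation of the cubic Szeg\H{o} equation and related systems. arXiv:2002.07785.

\bibitem{BDGL} I. Binder, D. Damanik, M. Goldstein and M. Luki\'c. Almost periodicity in time of solutions of the KdV equation. \emph{Duke Math. J.} 167 (2018).

\bibitem{DIZ} P. Deift, A. Its and X. Zhou. A Riemann--Hilbert approach to asymptotic problems arising in the theory of random matrix models, and also in the theory of integrable statistical mechanics. \emph{Ann. of Math.} 146 (1997).

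\bibitem{EMT} I. Egorova, J. Michor and G. Teschl. Soliton solutions of the Toda hierarchy on quasi-periodic backgrounds revisited. arXiv:nlin/0609016.

\bibitem{GG10} P. G\'erard and S. Grellier. The cubic Szeg\H{o} equation. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 43 (2010).

\bibitem{GG12} P. G\'erard and S. Grellier. Invariant tori for the cubic Szeg\H{o} equation. \emph{Invent. Math.} 187 (2012).

\bibitem{GG14} P. G\'erard and S. Grellier. Multiple singular values of Hankel operators. arXiv:1402.1716.

\bibitem{GG17} P. G\'erard and S. Grellier. \emph{The cubic Szeg\H{o} equation and Hankel operators}. Ast\'erisque 389 (2017).

\bibitem{GG20} P. G\'erard and S. Grellier. On a damped Szeg\H{o} equation (with an appendix in collaboration with C. Klein). arXiv:1912.10933.

\bibitem{GG26} P. G\'erard and S. Grellier. Soliton and breather resolution for the cubic Szeg\H{o} flow on the line. arXiv:2606.20775.

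\bibitem{GL} P. G\'erard and E. Lenzmann. The half-wave maps equation on $\T$: global well-posedness in $H^{1/2}$ and almost periodicity. arXiv:2602.20895.

\bibitem{HKR} A. Hone, V. Kuznetsov and O. Ragnisco. B\"acklund transformations for the $sl(2)$ Gaudin magnet. \emph{J. Phys. A} 34 (2001).

\bibitem{KV} V. Kuznetsov and P. Vanhaecke. B\"acklund transformations for finite-dimensional integrable systems: a geometric approach. \emph{J. Geom. Phys.} 44 (2002).

\bibitem{Pe} V. Peller. \emph{Hankel operators and their applications}. Springer, 2003.

\bibitem{SY} M. Sodin and P. Yuditskii. Almost periodic Jacobi matrices with homogeneous spectrum, infinite-dimensional Jacobi inversion, and Hardy spaces of character-automorphic functions. \emph{J. Geom. Anal.} 7 (1997).

\bibitem{Th1} J. Thirouin. Optimal bounds for the growth of Sobolev norms of solutions of a quadratic Szeg\H{o} equation. arXiv:1710.01512.

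\bibitem{Th2} J. Thirouin. Classification of traveling waves for a quadratic Szeg\H{o} equation. arXiv:1802.02365.

\bibitem{Th3} J. Thirouin. About the quadratic Szeg\H{o} hierarchy. arXiv:1804.01261.

\bibitem{VY} A. Volberg and P. Yuditskii. Kotani--Last problem and Hardy spaces on surfaces of Widom type. \emph{Invent. Math.} 197 (2014).

\bibitem{Xu} H. Xu. The cubic Szeg\H{o} equation with a linear perturbation. arXiv:1508.01500.

\bibitem{Yu} P. Yuditskii. On the Direct Cauchy Theorem in Widom domains: positive and negative examples. arXiv:1007.4901.

\end{thebibliography}

\end{document}
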